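\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\fD}{\mathcal{D}}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The sharp threshold for curved two-point patterns]{The sharp dimensional threshold for curved two-point patterns in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
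How large can the Hausdorff dimension of a planar Borel set be if no two of its points differ by $(t,t^2)$ with $t\neq0$? Kuca, Orponen, and Sahlsten showed that the answer is less than $2$ and suspected it to be $3/2$. We prove that it is exactly $7/4$. The same threshold holds for every smooth arc that passes through the origin with nonzero curvature. The upper bound comes from an inequality for nonnegative functions: the count of parabolic patterns, weighted by $|t|^{-1/2}$, dominates the parabolic energy of dimension $5/2$. This inequality is false for signed functions, and its proof is nonlinear. It also gives the sharp threshold $5/2$ in the parabolic metric, an endpoint result in terms of capacity, and a gap estimate with the optimal exponent for sets of positive measure.
\end{abstract}

\maketitle

\section{Introduction}

Sets of nearly full Hausdorff dimension are known to contain two-point patterns along any prescribed curve of finite type. In this article we find the exact dimension at which such patterns are forced, in the basic case of a planar curve with nonzero curvature.

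We use the following terms.
\begin{itemize}
\item A \emph{curved arc} is a set $\Gamma=\Phi([-1,1])$, where $\Phi\colon[-1,1]\to\R^2$ is smooth, vanishes at $0$ and nowhere else, and satisfies $\det(\Phi'(0),\Phi''(0))\ne0$. The model is the parabola $\gamma(t):=(t,t^2)$.
\item A \emph{$\Gamma$-pattern} is a pair of points whose difference lies in $\Gamma\setminus\{0\}$. A \emph{parabolic pattern} is a pair $\{p,p+\gamma(t)\}$ with $t\in\R\setminus\{0\}$, and $|t|$ is its \emph{gap}.
\item The \emph{parabolic dimension} of a planar set is its Hausdorff dimension in the metric $\max\{|x-x'|,|y-y'|^{1/2}\}$.
\end{itemize}

The search for parabolic patterns is a continuous form of the problem of Furstenberg \cite{Fur} and S\'ark\"ozy \cite{Sar} on square differences. It was introduced by Kuca, Orponen, and Sahlsten \cite{KOS}, who found such a pattern in every compact set of dimension at least $2-\varepsilon$, for a small unspecified $\varepsilon>0$. H\"older graphs give pattern-free sets of dimension $3/2$. The authors of \cite{KOS} suspected that $3/2$ is the true threshold, and they asked whether parabolic dimension greater than $2$ suffices. Bruce and Pramanik \cite{BP} extended the existence theorem to all curves of finite type in $\R^d$. They also proposed that dimensional thresholds should correspond to classes of curves for which they are sharp.

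\subsection{Statement of results}
Our main result solves the problem of \cite{KOS} and exhibits a class of the kind proposed in \cite{BP}.

\begin{theorem}\label{main}
Let $\Gamma\subset\R^2$ be a curved arc.
\begin{enumerate}
\item[(i)] Every Borel set $K\subseteq\R^2$ with $\dimH K>7/4$ contains a $\Gamma$-pattern.
\item[(ii)] There is a compact set $K\subset\R^2$ with $\dimH K=7/4$ that contains no $\Gamma$-pattern.
\end{enumerate}
\end{theorem}

Part (i) rests on a scale-invariant inequality. We write frequencies as $\zeta=(\xi,\eta)$, and for a function or finite measure $f$ we set
\[
\widehat f(\zeta):=\int e^{-ip\cdot\zeta}f(p)\,dp,\qquad
d\nu_f:=(2\pi)^{-2}|\widehat f(\zeta)|^2\,d\zeta,\qquad
\|\zeta\|:=\max\{|\xi|,|\eta|^{1/2}\}.
\]
The weighted pattern count and the parabolic energy of dimension $5/2$ are
\[
\Lambda(f):=\int_\R\int_{\R^2}f(p)f(p+\gamma(t))\,dp\,\frac{dt}{|t|^{1/2}},
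\qquad
\En(f):=\int\|\zeta\|^{-1/2}\,d\nu_f(\zeta).
\]

\begin{theorem}\label{energy}
Every nonnegative $f\in C_c^\infty(\R^2)$ satisfies $\En(f)\le1400\,\Lambda(f)$.
\end{theorem}

The reverse bound $\Lambda(f)\lesssim\En(f)$ follows from Proposition \ref{multiplier} below, so the two quantities are comparable. Theorem \ref{energy} has two further consequences.

\begin{corollary}\label{endpoint}
A compact set $K\subset\R^2$ contains a parabolic pattern whenever it supports a probability measure $\mu$ with $\En(\mu)<\infty$. This is the case if $K$ has positive $7/4$-dimensional Riesz capacity, or if its parabolic dimension exceeds $5/2$. The number $5/2$ cannot be lowered.
\end{corollary}

\begin{corollary}\label{gap}
Every set $S\subseteq[0,1]^2$ of Lebesgue measure $|S|>0$ contains a parabolic pattern with gap at least $c_0|S|^2$, where $c_0>0$ is absolute. The exponent $2$ cannot be lowered.
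\end{corollary}

For comparison, the gap bound that follows from the work of Christ, Durcik, and Roos \cite{CDR} is $\exp(-\exp(|S|^{-C}))$; see \cite{KOS,DKS}, and see \cite{CM} for general polynomial curves. The method of \cite{KOS} has also been applied to three-point patterns in sets of nearly full dimension \cite{Zhu,CLS}.

Several earlier ideas enter the proofs. Detecting differences by a measure whose Fourier transform is nearly nonnegative is the principle behind van der Corput sets \cite{KM} and the linear programming bounds for distance-avoiding sets \cite{OV}. That principle alone does not prove Theorem \ref{energy}, because the multiplier of $\Lambda$ changes sign. In the setting of positive density, DeCorte, Oliveira, and Vallentin \cite{DOV} went beyond it by using forms that are positive only on nonnegative functions. Our additional input is a lower bound for an odd operator on the support of a positive function. It is in the spirit of work on symmetric measures \cite{MP} and on signed Riesz kernels of fractional order \cite{MPV}, although we use no result from those papers.

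The arithmetic input to Theorem \ref{main}(ii), Lemma \ref{points}, is Pohoata's trace-zero construction \cite{Poh}, which builds on \cite{HPVZ}. Our iteration of it is modelled on Ruzsa's alternation of restricted and free digits \cite{Ruz}; see also \cite{LZ} for a recursive construction in a related problem.

We do not determine the threshold for curves of higher type, for curves in higher dimensions, or for arcs that end at the origin. The proof of Theorem \ref{energy} uses both halves of the parabola.

\subsection{Proof structure}
Section \ref{sec2} deduces Theorem \ref{energy} and all the existence statements from three propositions.
\begin{itemize}
\item Proposition \ref{multiplier} computes the multiplier of $\Lambda$. It is positive except on a sequence of thin parabolic bands.
\item Proposition \ref{single} is an inequality at a single scale. It is the step that uses $f\ge0$.
\item Proposition \ref{average} shows that this inequality, averaged over all scales, compensates for the negative bands.
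\end{itemize}
Section \ref{sec3} constructs the examples. The three propositions are proved in Sections \ref{sec4}, \ref{sec5}, and \ref{sec6}, and three lemmas of a computational nature are proved in the Appendix. Decimal bounds are rounded in the direction that preserves the stated inequality.

\section{Sets of dimension above $7/4$ contain patterns}\label{sec2}

\subsection{Normalization}
An invertible linear map does not affect Theorem \ref{main}. We may therefore assume that, in a neighbourhood of the origin, $\Gamma$ coincides with the graph of a smooth function
\begin{equation}\label{standard}
\Psi(t)=t^2+O(|t|^3)
\end{equation}
defined on both sides of $t=0$.

The dilations $(\xi,\eta)\mapsto(T\xi,T^2\eta)$ preserve the quantities
\begin{equation}\label{cz}
c:=\frac{|\eta|}{\xi^2},\qquad z:=\frac1{8c},\qquad\theta:=z-\frac\pi8 .
\end{equation}
We ignore the null set $\xi\eta=0$. If $g\ge0$ is even in each variable, its average over these dilations is described by
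\[
[g](c):=\int_0^\infty g(\xi,c\xi^2)\,\frac{d\xi}{\xi^{1/2}},
\]
in the sense that
\begin{equation}\label{orbit}
\int_0^\infty g(T\xi,T^2\eta)\,\frac{dT}{T^{1/2}}=|\xi|^{-1/2}[g](c).
\end{equation}

\subsection{Three key propositions}

\subsubsection{The multiplier of the pattern count}
With $J_{-1/4}$ the Bessel function, put
\[
R(c):=\sqrt{2\pi z}\,J_{-1/4}(z)\cos\theta .
\]
This function is $O(\min\{1,c^{-1/4}\})$, and it equals $2\cos^2\theta+O(c)$ as $c\to0$.

\begin{proposition}\label{multiplier}
For every real $f\in C_c^\infty(\R^2)$,
\[
\Lambda(f)=\sqrt{2\pi}\int R(c)\,|\xi|^{-1/2}\,d\nu_f .
\]
\end{proposition}

The zeros of $J_{-1/4}(z)$ and $\cos\theta$ are close but not equal, and $R$ is negative between them. The first such interval is $1.963\ldots<z<2.006\ldots$. Thus $\Lambda(f)$ can be negative for signed $f$.

\subsubsection{An inequality at one scale}
Fix $a:=10^5$ and $N:=10^6$. We will compare the two symbols
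\[
\ell(\xi):=\frac{2\xi}{1+\xi^2},\qquad
b(\zeta):=2\int_0^\infty e^{-t}\sin(\xi t)\cos(\eta t^2)\,dt .
\]
Let $\kappa(\xi):=|\xi|^{-1/2}$ for $|\xi|\ge1$ and $\kappa(\xi):=(3-|\xi|)/2$ for $|\xi|\le1$. Define the weights
\[
q:=e^{-|\zeta|^2/a^2},\qquad
\omega:=\Big(1+\frac{|\zeta|^2}{N^2}\Big)^{-1/6},\qquad
m:=\frac{\kappa\,\omega}{32},\qquad
M:=\frac{(N+|\eta|)^{1/2}}{N+|\xi|+|\eta|}.
\]
A \emph{splitting} is a decomposition $b=b^\flat+b^\sharp$ into bounded real measurable functions that are odd in $\xi$ and even in $\eta$. Given a splitting, set
\begin{equation}\label{defU}
E:=q(b^\flat-\ell)^2+(1-q)(b^\flat)^2,\qquad
U:=m+\frac{11M}{200}+\frac{E}{4m}+\frac{11(b^\sharp)^2}{2M}.
\end{equation}

\begin{proposition}\label{single}
For every splitting and every nonnegative $f\in C_c^\infty(\R^2)$,
\[
\int\tfrac12q\ell^2\,d\nu_f\le\int U\,d\nu_f+\iint e^{-|t|}f(p)f(p+\gamma(t))\,dp\,dt .
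\]
\end{proposition}

\subsubsection{Positivity after averaging}

\begin{proposition}\label{average}
There is a splitting such that, for all $c>0$,
\[
F(c):=[\tfrac12q\ell^2](c)-[U](c)+160R(c)\ge\tfrac1{20}\min\{1,c^{-1/4}\}.
\]
\end{proposition}

\subsection{Proof of Theorem \ref{energy}, assuming Propositions \ref{multiplier}--\ref{average}}
Apply Proposition \ref{single} to $f(Tx,T^2y)$. After changing variables, we obtain
\[
\int(\tfrac12q\ell^2)(T\xi,T^2\eta)\,d\nu_f
\le\int U(T\xi,T^2\eta)\,d\nu_f+\frac1T\iint e^{-|t|/T}f(p)f(p+\gamma(t))\,dp\,dt .
\]
Integrate against $T^{-1/2}dT$. By \eqref{orbit} and the identity $\int_0^\infty e^{-|t|/T}T^{-3/2}dT=\sqrt\pi\,|t|^{-1/2}$,
\[
\int[\tfrac12q\ell^2]\,|\xi|^{-1/2}d\nu_f\le\int[U]\,|\xi|^{-1/2}d\nu_f+\sqrt\pi\,\Lambda(f).
\]
All terms are finite, since $|\xi|^{-1/2}d\nu_f$ is a finite measure and $[U]$ is bounded by Proposition \ref{average}. Note that $|\xi|^{-1/2}\min\{1,c^{-1/4}\}=\|\zeta\|^{-1/2}$. Propositions \ref{average} and \ref{multiplier} now give
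\[
\frac{\En(f)}{20}\le\int F(c)\,|\xi|^{-1/2}d\nu_f\le\Big(\sqrt\pi+\frac{160}{\sqrt{2\pi}}\Big)\Lambda(f)\le70\,\Lambda(f).
\]
This proves the theorem. \qed

\begin{remark}
The mechanism is as follows. If $\Lambda(f)$ is much smaller than $\En(f)$, then most of the energy of $f$ lies where $\cos\theta$ is nearly zero. The symbol $ib$ belongs to an odd operator along the parabolas $\pm\gamma$, and this operator is small on the support of $f$ because there are few patterns. The stationary phase term of $b$ carries approximately the factor $\sin2\theta$, so $b$ is close to $\ell$ where the energy lies. Hence the horizontal operator with symbol $i\ell$ is small on the support of $f$ as well. Lemma \ref{odd} below shows that this is impossible for a nonnegative function.
\end{remark}

\subsection{From the energy inequality to patterns}
Patterns with small gap are controlled by the following estimate, proved in the Appendix.

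\begin{lemma}\label{short}
The function $k_\tau(\zeta):=\int_{|t|\le\tau}e^{i\zeta\cdot\gamma(t)}|t|^{-1/2}dt$ satisfies $|k_\tau(\zeta)|\lesssim\min\{\tau^{1/2},\|\zeta\|^{-1/2}\}$, uniformly in $\tau>0$.
\end{lemma}

\begin{lemma}\label{stable}
Let $\mu_j$ be probability measures on $[0,1]^2$ such that
\begin{equation}\label{tight}
\lim_{T\to\infty}\ \sup_j\int_{\|\zeta\|>T}\|\zeta\|^{-1/2}\,d\nu_{\mu_j}=0,
\end{equation}
and suppose that $\Psi_j(t)\to t^2$ in $C^2([-2,2])$. Then for all large $j$, two points of $\supp\mu_j$ differ by $(t,\Psi_j(t))$ with $0<|t|\le2$.
\end{lemma}

\begin{proof}
Let $f=\mu_j*\varphi_h$, where $\varphi_h$ is a smooth probability density supported in the disc of radius $h\le1/2$ about the origin. All bounds below are uniform in $h$. We have $|\widehat f|\le|\widehat{\mu_j}|\le1$ everywhere and $|\widehat f|\ge1/2$ on a fixed disc. By Theorem \ref{energy}, $\Lambda(f)\ge3c_1$ for an absolute constant $c_1>0$. Only $|t|\le2$ contributes to $\Lambda(f)$. Recall that
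\begin{equation}\label{corr}
\int f(p)f(p+v)\,dp=\int e^{iv\cdot\zeta}\,d\nu_f(\zeta).
\end{equation}
By Lemma \ref{short} and \eqref{tight}, there is $\tau>0$, independent of $j$, such that the range $|t|\le\tau$ contributes at most $c_1$ to $\Lambda(f)$.

The functions $\int_{\tau\le|t|\le2}e^{i(\xi t+\eta\Psi_j(t))}|t|^{-1/2}dt$ converge locally uniformly to $k_2-k_\tau$. By van der Corput's lemma \cite[Ch.~VIII, \S1.2]{Stein}, they are $O_\tau((1+|\zeta|)^{-1/2})$ for large $j$, and hence $O_\tau(\|\zeta\|^{-1/2})$. Using \eqref{tight} and \eqref{corr} again, we find that
\[
\int_{\tau\le|t|\le2}\int f(p)f\big(p+(t,\Psi_j(t))\big)\,dp\,\frac{dt}{|t|^{1/2}}\ge c_1
\]
for all large $j$. So the $h$-neighbourhood of $\supp\mu_j$ contains the desired pair with $\tau\le|t|\le2$. Let $h\to0$ and use compactness.
\end{proof}

Let $\fD_k$ be the grid of half-open dyadic boxes of size $2^{-k}\times4^{-k}$. Suppose that $\sigma>5/2$ and that a probability measure $\mu$ satisfies $\mu(Q)\le C2^{-k\sigma}$ for all $k\ge0$ and $Q\in\fD_k$. We claim that
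\begin{equation}\label{tail}
\int_{\|\zeta\|>T}\|\zeta\|^{-1/2}\,d\nu_\mu\lesssim_\sigma C\,T^{5/2-\sigma}\qquad(T\ge1).
\end{equation}
Indeed, the uniform probability density $g$ on a box of $\fD_k$ has $|\widehat g|\ge1/2$ on $\{\|\zeta\|\le2^k\}$. This set therefore has $\nu_\mu$-measure at most $4\|\mu*g\|_2^2\le4\|\mu*g\|_\infty\lesssim C2^{k(3-\sigma)}$. Summing over dyadic shells gives \eqref{tail}.

\begin{proof}[Proof of Theorem \ref{main}(i)]
As in \cite{KOS,BP}, we rescale a box of high density. By Frostman's lemma \cite[Theorem 2.7]{Mat}, $K$ contains the compact support of a nonzero measure $\mu$ with $\mu(B(p,r))\le r^s$ for some $s>7/4$. Then $\mu(Q)\lesssim2^{-k(2s-1)}$ for $Q\in\fD_k$, $k\ge0$. Fix $\sigma\in(5/2,2s-1)$.

For each $j\ge1$, the quantity $2^{k\sigma}\mu(Q)$ attains a positive maximum over $k\ge j$ and $Q\in\fD_k$, say at $Q_j\in\fD_{k_j}$. Let $\mu_j$ be the probability measure obtained by rescaling $\mu|_{Q_j}$ to the unit square. By maximality, $\mu_j(Q)\le2^{-k\sigma}$ for all $k\ge0$ and $Q\in\fD_k$. Thus \eqref{tight} follows from \eqref{tail}. Apply Lemma \ref{stable} with $\Psi_j(t):=4^{k_j}\Psi(2^{-k_j}t)$. Undoing the rescaling gives two points of $K$ that differ by $(2^{-k_j}t,\Psi(2^{-k_j}t))\in\Gamma\setminus\{0\}$.
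\end{proof}

\begin{proof}[Proof of the existence statements in Corollaries \ref{endpoint} and \ref{gap}]
If $\En(\mu)<\infty$, move $\mu$ into the unit square by a translation and a parabolic dilation, and apply Lemma \ref{stable} to constant sequences. The $7/4$-dimensional Riesz energy of $\mu$ is a multiple of $\int|\zeta|^{-1/4}d\nu_\mu$ \cite[\S3.5]{Mat}, and $\|\zeta\|^{-1/2}\lesssim|\zeta|^{-1/4}$ for $|\zeta|\ge1$. This handles sets of positive capacity. If the parabolic dimension exceeds $5/2$, the parabolic Frostman lemma \cite[\S3]{KOS} provides a measure to which \eqref{tail} applies.

In Corollary \ref{gap} we may take $S$ compact, at the cost of halving its measure. Suppose that $S$ has no parabolic pattern with gap at least $\tau$. The same is then true of the support of $f=\mathbf 1_S*\varphi_h$ for small $h$. Since $0\le f\le1$, Theorem \ref{energy} gives $|S|^2\lesssim\En(f)\lesssim\Lambda(f)\le4\tau^{1/2}|S|$. Hence $\tau\gtrsim|S|^2$.
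\end{proof}

\section{Pattern-free sets of dimension $7/4$}\label{sec3}

This section proves Theorem \ref{main}(ii) and the sharpness of the two corollaries. Write $\Delta(x,y):=y-x^2$. We begin with the construction from \cite{Poh}, in the form that we need.

\begin{lemma}\label{points}
For every $\varepsilon>0$ and all sufficiently small $\lambda>0$, there is a finite set $P\subset[0,1/2]^2$ with $\#P\ge\lambda^{-3/2+\varepsilon}$ such that $|\Delta(p-p')|\ge13\lambda$ for all distinct $p,p'\in P$.
\end{lemma}

\begin{proof}
Fix a totally real number field in $\R$ of degree $n>1/\varepsilon$, for instance a real cyclotomic field. Let $X$ be the set of its algebraic integers all of whose conjugates lie in $[-T,T]$. Let $Y$ be the set of its algebraic integers of trace zero all of whose conjugates lie in $[-T^2,T^2]$. Counting lattice points gives $\#X\gtrsim T^n$ and $\#Y\gtrsim T^{2n-2}$, with constants depending on the field.

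For distinct $(x,y),(x',y')\in X\times Y$, the algebraic integer $(y-y')-(x-x')^2$ is nonzero. Indeed, its trace is negative unless $x=x'$, and in that case $y\ne y'$. Its norm has modulus at least $1$ and its conjugates have modulus at most $6T^2$, so its own modulus is at least $(6T^2)^{1-n}$. Take
\[
P:=\Big\{\Big(\frac14+\frac{x}{4T},\ \frac14+\frac{y}{16T^2}\Big):x\in X,\ y\in Y\Big\},
\]
with $T$ a small fixed multiple of $\lambda^{-1/(2n)}$. Then $P$ has the required separation, and $\#P\gtrsim\lambda^{-3/2+1/n}$.
\end{proof}

The squares making up $S:=P+[0,\lambda]^2$ are disjoint, and no parabolic pattern joins two of them. Thus $|S|\ge\lambda^{1/2+\varepsilon}$, while every gap in $S$ is at most $\lambda$. This completes the proof of Corollary \ref{gap}.

\subsection{The construction}
Let $\lambda_i:=1/(i+20)$, $\rho_i:=\lambda_1\cdots\lambda_i$, and $\rho_0:=1$. Choose nonempty sets $P_i\subset[0,1/2]^2$ with the separation property of Lemma \ref{points} for $\lambda=\lambda_i$, and with $\#P_i\ge\lambda_i^{-3/2+o(1)}$. The \emph{digits} at stage $i$ are the points
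\[
e=p+k\lambda_i^2(1,9),\qquad p\in P_i,\quad k\in\{0,1,\dots,\lambda_i^{-1}-1\}.
\]
To $e$ we attach the box $e+[0,\lambda_i]\times[0,\lambda_i^2]$. It lies in $p+[0,2\lambda_i]\times[0,9\lambda_i]\subset[0,1]^2$.

Let $v$ be the difference of two points from the boxes of distinct pairs $(p,k)$ and $(p',k')$. If $p\ne p'$, then $|\Delta(v)|\ge(13-9-3)\lambda_i$. If $p=p'$, then $|v_2|\ge8\lambda_i^2$ and $v_1^2\le4\lambda_i^2$. In both cases $|\Delta(v)|\ge\lambda_i^2$.

Let $K$ be the compact set of all sums
\[
\sum_{i\ge1}(\rho_{i-1}e_{i,1},\ \rho_{i-1}^2e_{i,2}),
\]
where $e_i=(e_{i,1},e_{i,2})$ is a digit at stage $i$, with parameters $(p_i,k_i)$. Suppose that the digits of two points of $K$ first differ at stage $i$. By the previous paragraph and rescaling, their difference $v$ satisfies
\begin{equation}\label{sep}
|v_1|\le\rho_{i-1},\qquad|\Delta(v)|\ge\rho_i^2 .
\end{equation}
In particular, $K$ contains no parabolic pattern. By \eqref{standard}, a small vector $v\in\Gamma$ has $|\Delta(v)|\lesssim|v_1|^3$, whereas $\rho_{i-1}^3=o(\rho_i^2)$. So if we fix sufficiently many initial digits, we obtain a compact set $K'\subset K$ with no $\Gamma$-pattern.

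\subsection{Proof of Theorem \ref{main}(ii)}
Choose all the $p_i$ and $k_i$ independently and uniformly, and let $\mu$ be the distribution of the resulting point of $K$. The first coordinate of this point is
\[
\sum_i\rho_{i-1}p_{i,1}+\sum_ik_is_i,\qquad s_i:=\rho_i\lambda_i .
\]
For $i\ge2$ we have $0\le k_is_i\le\rho_i-s_i\le s_{i-1}-s_i$. By telescoping, the sums $\sum_{i\le j}k_is_i$ of distinct strings $(k_1,\dots,k_j)$ are $s_j$-separated, and $0\le\sum_{i>j}k_is_i\le s_j$.

Let $G$ be a disc of small diameter $h$. Let $i$ be the largest index with $\rho_i^2>2h$, and let $j$ be the largest index with $s_j\ge h$. Then $\rho_i=h^{1/2+o(1)}$ and $\rho_j=h^{1+o(1)}$. By \eqref{sep}, all points of $K\cap G$ have the same $p_1,\dots,p_i$. Given the entire sequence $(p_l)$, at most three strings $(k_1,\dots,k_j)$ can produce a point of $G$, and each has probability $\rho_j$. Therefore
\[
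\mu(G)\le3\rho_j\prod_{l\le i}(\#P_l)^{-1}\le\rho_j\,\rho_i^{3/2-o(1)}=h^{7/4-o(1)} .
\]
Since $\mu(K')>0$, the mass distribution principle gives $\dimH K'\ge7/4$. Part (i) of the theorem gives equality. \qed

The same bound gives $\mu(Q)\le2^{-k(5/2-o(1))}$ for $Q\in\fD_k$. Hence $K$ has parabolic dimension at least $5/2$, which completes the proof of Corollary \ref{endpoint}.

\section{The multiplier: Proof of Proposition \ref{multiplier}}\label{sec4}

Insert the factor $e^{-\varepsilon t^2}$ into $\Lambda(f)$ and apply \eqref{corr}. Put $Z:=\varepsilon-i\eta$. Expanding $e^{i\xi t}$ in a power series shows that the resulting multiplier is
\[
\int_\R e^{-Zt^2+i\xi t}\,\frac{dt}{|t|^{1/2}}
=\Gamma(\tfrac14)\,Z^{-1/4}\,{}_1F_1\Big(\frac14;\frac12;-\frac{\xi^2}{4Z}\Big).
\]
From now on $\Gamma(\cdot)$ denotes the gamma function. Euler's integral expresses ${}_1F_1(\frac14;\frac12;v)$ as an average of $e^{sv}$ over $s\in[0,1]$. The multiplier is therefore bounded by $\Gamma(\frac14)|\eta|^{-1/4}$, and we may let $\varepsilon\to0$ by dominated convergence. Kummer's formula \cite[(10.16.5)]{DLMF} reads
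\[
{}_1F_1(\tfrac14;\tfrac12;-2iz)=\Gamma(\tfrac34)\,e^{-iz}(z/2)^{1/4}J_{-1/4}(z).
\]
We also have $\Gamma(\frac14)\Gamma(\frac34)=\sqrt2\,\pi$ and $|\eta|^{-1/4}=(8z)^{1/4}|\xi|^{-1/2}$. So the limiting multiplier is $2\pi z^{1/2}|\xi|^{-1/2}J_{-1/4}(z)e^{-i\theta}$ for $\eta>0$, and its complex conjugate for $\eta<0$. Taking real parts proves the proposition. \qed

We next record lower bounds for $R$. Define $\beta\in(-\pi/2,\pi/2]$ and $u\in[0,2]$ by
\[
\theta\equiv\frac\pi2+\beta\pmod\pi,\qquad u:=2|\sin\beta|=2|\cos\theta| .
\]
Then $\sin2\theta=-\sin2\beta$ and $|\sin2\theta|\le u$.

\begin{lemma}
We have
\begin{align}
R(c)&\ge1.32\min\{1,c^{-1/4}\}&&\text{if }c\ge1/8,\label{Rlarge}\\
R(c)&\ge\tfrac12(1-3.3c^2)u^2-\tfrac34cu\,\mathbf 1_{\beta>0}&&\text{if }c\le1/8.\label{Rsmall}
\end{align}
\end{lemma}

\begin{proof}
For $z\le1$, the first two terms of the alternating series for $J_{-1/4}$ give
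\[
R\ge2.43\,z^{1/4}(1-z^2/3)\cos(z-\pi/8).
\]
For $z\le1/8$, the right side is at least $2.43\cdot\frac{191}{192}\cos(\pi/8)\,(8c)^{-1/4}\ge1.32c^{-1/4}$. On $[1/8,1]$ it is log-concave and at least $1.32$ at both ends. This proves \eqref{Rlarge}.

Hankel's integral \cite[\S7.2]{Wat} states that $J_{-1/4}(z)=\sqrt{2/(\pi z)}\,\Re(e^{i\theta}H)$, where
\[
H:=\frac1{\Gamma(\frac14)}\int_0^\infty e^{-s}s^{-3/4}(1+4ics)^{-3/4}\,ds .
\]
For $v\ge0$ we have $-\frac34v\le\Im(1+iv)^{-3/4}\le0$ and, by Taylor's theorem, $\Re(1+iv)^{-3/4}\ge1-\frac{21}{32}v^2$. Hence $-\frac34c\le\Im H\le0$ and $\Re H\ge1-3.3c^2$. Since $R=\frac12u^2\Re H+\sin(2\beta)\Im H$, we obtain \eqref{Rsmall}.
\end{proof}

\section{Odd operators on positive functions: Proof of Proposition \ref{single}}\label{sec5}

The symbols $i\ell$ and $ib$ are the multipliers of the operators
\begin{align*}
Lf(x,y)&:=\int_\R\sgn(t)e^{-|t|}f(x+t,y)\,dt,\\
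Bf(x,y)&:=\frac12\sum_\pm\int_\R\sgn(t)e^{-|t|}f(x+t,y\pm t^2)\,dt .
\end{align*}
Since $(t,-t^2)=-\gamma(-t)$, every $f\ge0$ satisfies
\begin{equation}\label{Bsmall}
\int f\,|Bf|\le\iint e^{-|t|}f(p)f(p+\gamma(t))\,dp\,dt .
\end{equation}

\subsection{A lower bound on horizontal lines}

\begin{lemma}\label{odd}
Every nonnegative Schwartz function $h$ on $\R^2$ satisfies $\int h\,|Lh|\ge\frac12\int|Lh|^2$.
\end{lemma}

\begin{proof}
Fix $y$ and let $g(x):=\int e^{-|t|}h(x+t,y)\,dt$. Then $g'=Lh$ and $g-g''=2h$. Because $h\ge0$, we also have $|g'|\le g$. The function $2g''|g'|$ is the derivative of $g'|g'|$, so its integral is zero. Therefore
\[
2\int h\,|g'|\,dx=\int g\,|g'|\,dx\ge\int|g'|^2\,dx .
\]
Now integrate in $y$.
\end{proof}

\subsection{Two bilinear estimates}
Let $\phi$ be the Gaussian probability density with $\widehat\phi=\sqrt q$.

\begin{lemma}\label{bilinear}
If $f\in C_c^\infty(\R^2)$ is nonnegative and $g\in L^2(\R^2)$, then
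\begin{align}
\int f|g|&\le\int m\,d\nu_f+\int\frac{d\nu_g}{4m},\label{bil1}\\
\|\phi*(fg)\|_1&\le\frac{11}{200}\int M\,d\nu_f+\frac{11}2\int\frac{d\nu_g}{M}.\label{bil2}
\end{align}
\end{lemma}

\begin{proof}
The function $\kappa$ is even, convex on $[0,\infty)$, and tends to zero. By P\'olya's criterion it is the Fourier transform of a finite positive measure. So is $\omega$, which is a mixture of Gaussians. Hence $m=\widehat k$ for a finite positive measure $k$. For any measurable $\psi$ with $|\psi|\le1$,
\[
\int m\,d\nu_{\psi f}=\iint(\psi f)(p-v)\overline{(\psi f)(p)}\,dp\,dk(v)\le\iint f(p-v)f(p)\,dp\,dk(v)=\int m\,d\nu_f .
\]
Choose $\psi$ so that $\int f|g|=\int g\,\overline{\psi f}$. Plancherel's theorem and the inequality $xy\le mx^2+y^2/(4m)$ give \eqref{bil1}.

For \eqref{bil2}, put $\chi_p:=\phi(p-\cdot)^{1/2}$. In the same way,
\[
|\phi*(fg)(p)|=\Big|\int(\chi_pf)(\chi_pg)\Big|\le\frac1{20}\int M\,d\nu_{\chi_pf}+5\int M^{-1}d\nu_{\chi_pg}.
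\]
Plancherel's theorem in $p$ gives $\int\nu_{\chi_pg}\,dp=\nu_g*\nu_{\chi_0}$, and likewise for $f$. Here $\nu_{\chi_0}$ is the Gaussian probability measure with standard deviation $a/2=N/20$ in each coordinate. Both partial derivatives of $\log M$ are bounded by $1/N$ in modulus. So for either sign,
\[
M^{\pm1}*\nu_{\chi_0}\le M^{\pm1}\Big(\frac1{\sqrt{2\pi}}\int_\R e^{|s|/20-s^2/2}\,ds\Big)^2\le\frac{11}{10}M^{\pm1}.
\]
Integrating in $p$ proves \eqref{bil2}.
\end{proof}

\subsection{Proof of Proposition \ref{single}}
Let $h:=\phi*f$, and let $B^\flat$ and $B^\sharp$ have multipliers $ib^\flat$ and $ib^\sharp$. Since $B=B^\flat+B^\sharp$,
\[
h(p)Lh(p)=\int\phi(v)f(p-v)\big(Lh(p)-B^\flat f(p-v)\big)\,dv+\phi*(fBf)(p)-\phi*(fB^\sharp f)(p).
\]
Put $g_v:=Lh(\cdot+v)-B^\flat f$. Taking $L^1$ norms and using Lemma \ref{odd}, we get
\[
\int\tfrac12q\ell^2\,d\nu_f\le\int h\,|Lh|\le\int\phi(v)\Big(\int f|g_v|\Big)dv+\int f|Bf|+\|\phi*(fB^\sharp f)\|_1 .
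\]
We have $\widehat{g_v}=i(\sqrt q\,\ell e^{iv\cdot\zeta}-b^\flat)\widehat f$ and
\[
\int\phi(v)\,\big|\sqrt q\,\ell e^{iv\cdot\zeta}-b^\flat\big|^2\,dv=q\ell^2-2q\ell b^\flat+(b^\flat)^2=E .
\]
Estimate the three terms on the right by \eqref{bil1}, \eqref{Bsmall}, and \eqref{bil2}, respectively. In view of \eqref{defU}, this gives the proposition. \qed

\section{Averages along parabolas: Proof of Proposition \ref{average}}\label{sec6}

Throughout this section $c>0$ is fixed, and all symbols are evaluated at $\zeta=(\xi,c\xi^2)$ with $\xi>0$. Integrals without limits are over $(0,\infty)$. We write
\[
r:=\frac\xi\eta=\frac1{c\xi},\qquad w(\xi):=\max\{1,\xi^{-1/2}\}.
\]

\subsection{Choice of the splitting}
The next two lemmas are proved in the Appendix. The first separates the stationary phase term of $b$ from the rest.

\begin{lemma}\label{symbol}
We have $b=b_0+b_1$, where
\[
b_0:=2\int e^{-\xi s}\cos(s)\cos(\eta s^2)\,ds,\qquad
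b_1:=\sqrt{\frac\pi\eta}\,e^{-r/2}\sin\Big(2\theta-\frac{cr^2}4\Big).
\]
Moreover:
\begin{enumerate}
\item[(a)] $|b|\le2\xi$, $|b_0|\le2/\xi$, and $|b-\ell|\le\min\{4\xi,24\eta^2\}$.
\item[(b)] If $c\ge1$, then $|b|\le2\xi/\eta$.
\item[(c)] $|b_0-\ell|\le48c^2$ and $\int(b_0-\ell)^2\,d\xi\le\min\{124c^4,\,4.72c^2\}$.
\end{enumerate}
\end{lemma}

Since $d\xi/\eta=-dr$, every weight $W\ge0$ satisfies
\begin{equation}\label{b1}
\int b_1^2\,W\,d\xi=\pi\int e^{-r}\sin^2\Big(2\theta-\frac{cr^2}4\Big)W\,dr .
\end{equation}

We define $b^\sharp:=b_1$ if $c<1/400$ and $\xi\ge N$, and $b^\sharp:=0$ otherwise. We extend $b^\sharp$ to the other quadrants by symmetry and put $b^\flat:=b-b^\sharp$. This is a splitting, because $|b|\le2$ and $|b_0|\le2/\xi$. As $\xi^{-1/2}/(4m)\le8w/\omega$, we have $[U]\le A+D$, where
\[
A:=[m]+\frac{11}{200}[M],\qquad
D:=8\int\frac{Ew}{\omega}\,d\xi+\frac{11}2\int\frac{(b^\sharp)^2}{M\xi^{1/2}}\,d\xi .
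\]

\begin{lemma}\label{weights}
For all $c>0$ we have $q/\omega\le\sqrt q$ and $(1-q)/\omega\le1.01|\zeta|^2/a^2$, and
\begin{equation}\label{Aall}
A\le\min\{0.955,\ 12c^{-1/4}\}.
\end{equation}
For $c\le1$ we also have
\begin{gather}
A\le A_1(c):=\frac1{32}\Big(\frac{25}6+\frac12\log\frac Nc\Big)+0.22\,(cN)^{-1/4},\label{A1}\\
\int\frac{(1-q)w}{\omega\,\xi^2}\,d\xi\le V(c):=0.0076\sqrt c+0.00003,\label{V}\\
[\tfrac12q\ell^2]\ge1.11.\label{gain}
\end{gather}
\end{lemma}

\subsection{Proof of Proposition \ref{average}}
We consider four ranges of $c$. In the first three, $b^\sharp=0$.

\subsubsection*{Case 1: $c\ge1$}
Here $E\le(\sqrt q\,\ell+|b|)^2$, so $D\le8(X+Y)^2$ with
\[
X^2:=\int\frac{q\ell^2w}\omega\,d\xi,\qquad Y^2:=\int\frac{b^2w}\omega\,d\xi .
\]
We have $\int\ell^2d\xi=\pi$, $\int\ell^2(w-1)\,d\xi\le4/15$, and $\int\ell^4w^2d\xi=1+\pi/4$. Since $q/\omega\le\sqrt q\le1$, it follows that $X^2\le\pi+4/15$. By the Cauchy--Schwarz inequality, we also have
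\[
X^4\le\Big(1+\frac\pi4\Big)\int e^{-c^2\xi^4/a^2}\,d\xi=\Big(1+\frac\pi4\Big)\Gamma(\tfrac54)\sqrt{a/c}.
\]
Thus $X\le\min\{1.85,\,4.76c^{-1/8}\}$. Next, substitute $s=\xi\sqrt c$ and use Lemma \ref{symbol}(a),(b) to get
\[
Y^2\le4c^{-5/4}\int\min\{s^{3/2},s^{-2}\}\Big(1+\frac{s^2+s^4}{N^2}\Big)^{1/6}ds\le4c^{-5/4}(1.4+0.04).
\]
Consequently,
\[
c^{1/8}(X+Y)\le\min\{1.85c^{1/8},\,4.76\}+2.4c^{-1/2}\le4.84 .
\]
For $c\ge1000$, the last step uses the second entry of the minimum. For $1\le c\le1000$, it uses the first entry and convexity in $\log c$. With \eqref{Aall}, we get $A+D\le200c^{-1/4}$. On the other hand, $160R\ge211c^{-1/4}$ by \eqref{Rlarge}. Hence $F\ge11c^{-1/4}$.

\subsubsection*{Case 2: $1/8\le c\le1$}
In this case and the next we use $D\le D_1+D_2$, where
\[
D_1:=8\int(b-\ell)^2w\,d\xi,\qquad D_2:=8\int\frac{(1-q)b^2w}\omega\,d\xi .
\]
By \eqref{b1}, $\int b_1^2\,d\xi\le\pi$. Lemma \ref{symbol}(a),(c) then gives
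\[
D_1\le8\big(\sqrt\pi+\sqrt{4.72}\big)^2+8\int_0^1 16\xi^2(\xi^{-1/2}-1)\,d\xi\le134 .
\]
Also $|b|\le(2+\sqrt{8\pi})/\xi$, so $D_2\le4$ by \eqref{V}. Hence $A+D\le139$, while $160R\ge211$.

\subsubsection*{Case 3: $1/400\le c\le1/8$}
This range contains the first negative bands. We will twice use the inequality $(x+y)^2\le\frac43x^2+4y^2$. By \eqref{b1} and Lemma \ref{symbol},
\[
D_1\le\frac{32\pi}3J+32\cdot124c^4+8\cdot24^2c^4\int_0^1\xi^8(\xi^{-1/2}-1)\,d\xi\le\frac{32\pi}3J+4000c^4,
\]
where
\[
J:=\int e^{-r}\sin^2\Big(2\beta-\frac{cr^2}4\Big)dr\le\min\Big\{1,\ 4\beta^2-2c\beta+\frac32c^2\Big\}.
\]
It follows that
\[
J\le\frac{\pi^2}8u^2+\frac32c^2+
\begin{cases}-cu&\text{if }\beta>0,\\ 2cu&\text{if }\beta\le0.\end{cases}
\]
Indeed, if $|\beta|\le\pi/4$, then $u\le2|\beta|\le\pi u/\sqrt8$. Otherwise $u>\sqrt2$, and the right side exceeds $1$. Combining this with \eqref{Rsmall}, we obtain for either sign of $\beta$
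\begin{equation}\label{D1}
160R-D_1\ge(38.6-264c^2)u^2-86.5\,cu-50.3c^2-4000c^4 .
\end{equation}

We turn to $D_2$. Since $cr^2/4=1/(4\eta)$, Lemma \ref{symbol} gives
\[
|b|\le\frac{2+u\sqrt{\pi/c}}\xi+\sqrt{\frac\pi\eta}\,\frac{e^{-r/2}}{4\eta}.
\]
We have $(1-q)/\omega\le1.01\eta^2(1+r^2)/a^2$ and $w\le1+\sqrt r$. So the squared norm of the last term in $L^2((1-q)w\,\omega^{-1}d\xi)$ is at most
\[
\frac{1.01\pi}{16a^2}\int e^{-r}(1+r^2)(1+\sqrt r)\,dr\le\frac2{a^2}\le10^{-6}V(c).
\]
By \eqref{V} and the triangle inequality,
\begin{equation}\label{D2}
D_2\le8V(c)\big(2.001+u\sqrt{\pi/c}\big)^2\le43V(c)+\frac{32\pi V(c)}c\,u^2 .
\end{equation}

Together, \eqref{A1}, \eqref{gain}, \eqref{D1}, and \eqref{D2} show that
\[
F(c)\ge1.11-I(c)+\big(\alpha(c)u^2-86.5\,cu\big),
\]
where
\[
I(c):=50.3c^2+4000c^4+43V(c)+A_1(c),\qquad
\alpha(c):=38.6-264c^2-\frac{32\pi V(c)}c .
\]
The function $I$ is convex in $\log c$, and $\alpha$ is concave in $c$. On any interval it therefore suffices to evaluate them at the endpoints. For $c\ge1/15$ we also know that $u=2\cos(\frac1{8c}-\frac\pi8)$ increases with $c$. This gives the following bounds.
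\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c|c|c}
\text{range of }c&I\le&\alpha\ge&u\ge&\alpha u^2-86.5cu\ge&F\ge\\ \hline
{[1/400,\,1/30]}&0.54&22&0&-0.10&0.47\\
{[1/30,\,1/15]}&0.80&32&0&-0.26&0.05\\
{[1/15,\,1/14]}&0.86&32&0.17&-0.13&0.12\\
{[1/14,\,1/12]}&1.04&32&0.42&0&0.07\\
{[1/12,\,1/8]}&2.28&32&0.89&15&13
\end{array}
\]
In the first two rows, the fifth column comes from the minimum $-(86.5c)^2/(4\alpha)$ of the quadratic. In the other rows, the quadratic is increasing on the stated range of $u$. Thus $F\ge1/20$ throughout.

\subsubsection*{Case 4: $c<1/400$}
The number $\sqrt E$ is the length of the vector $(\sqrt q\,(b^\flat-\ell),\sqrt{1-q}\,b^\flat)$. Hence
\[
\sqrt E\le|b_1|\mathbf 1_{\xi<N}+\sqrt{E_0},\qquad E_0:=q(b_0-\ell)^2+(1-q)b_0^2 .
\]
Define $W:=8w/\omega$ for $\xi<N$, and $W:=\frac{11}2M^{-1}\xi^{-1/2}$ for $\xi\ge N$. By the triangle inequality,
\begin{equation}\label{mink}
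\sqrt D\le\Big(\int b_1^2W\,d\xi\Big)^{1/2}+\Big(8\int\frac{E_0w}\omega\,d\xi\Big)^{1/2}.
\end{equation}
By Lemma \ref{symbol} and \eqref{V}, the second term is at most $\big(8(124c^4+48^2c^4+4V(c))\big)^{1/2}\le0.115$.

We claim that $W\le7(r^{1/2}+r^{-1/2})$.
\begin{itemize}
\item For $\xi\le1$, we have $W\le9\xi^{-1/2}=9\sqrt{cr}$.
\item For $1\le\xi<N$, we have $W\le8(2+r^{-2})^{1/6}$. This is at most $8\cdot6^{-1/6}(r^{1/2}+r^{-1/2})$, because $(1+r)^6\ge6(r+2r^3)$.
\item For $\xi\ge N$, we have $W\le\frac{11}2(\sqrt r+\sqrt{1+1/r})$. This is at most $\frac{55}8(r^{1/2}+r^{-1/2})$, because $r+\sqrt{1+r}\le\frac54(1+r)$.
\end{itemize}
Now use \eqref{b1} and the bound $|\sin(2\theta-cr^2/4)|\le u+cr^2/4$. The first term in \eqref{mink} is at most
\[
\sqrt{7\pi}\Big(u\sqrt{\Gamma(\tfrac32)+\Gamma(\tfrac12)}+\frac c4\sqrt{\Gamma(\tfrac{11}2)+\Gamma(\tfrac92)}\Big)\le7.65u+9.4c .
\]
Therefore $D\le(7.65u+0.14)^2$. By \eqref{Rsmall}, $160R\ge79.9u^2-0.3u$, and so
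\[
160R-D\ge21u^2-2.5u-0.02\ge-0.1 .
\]
Finally, \eqref{Aall} and \eqref{gain} give $F\ge1.11-0.955-0.1>1/20$. This completes the proof. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{short}}
The bound $O(\tau^{1/2})$ is trivial, and the range $|t|\le\|\zeta\|^{-1}$ contributes $O(\|\zeta\|^{-1/2})$. Divide the remaining range into pieces $T\le|t|\le2T$ with $T=2^k/\|\zeta\|$ and $k\ge0$. Note that $\max\{|\xi|T,|\eta|T^2\}\ge2^k$.

If $|\xi|/(|\eta|T)\notin[1,8]$, the derivative $\xi+2\eta t$ of the phase is monotone and has size $\gtrsim2^k/T$. By van der Corput's lemma, the piece contributes $O(T^{1/2}2^{-k})=O(2^{-k/2}\|\zeta\|^{-1/2})$. At most four values of $k$ remain. For these, the second derivative of the phase has size $\gtrsim2^k/T^2$, and the piece contributes $O(T^{1/2}2^{-k/2})=O(\|\zeta\|^{-1/2})$. Summing over $k$ proves the lemma. \qed

\subsection{Proof of Lemma \ref{symbol}}
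Write $b=\Im(G_++G_-)$, where
\[
G_\pm:=\int_0^\infty e^{-(1-i\xi)t\pm i\eta t^2}\,dt .
\]
The integrand of $G_+$ decays exponentially in the closed first quadrant, so we may move the contour to the positive imaginary axis. The integral $G_-$ equals the integral over the positive imaginary axis plus the integral along the path $i\infty\to0\to\infty$. The integrand decays exponentially for $\arg t\in[-\pi/4,0]$ and for $\arg t\in[\pi/2,3\pi/4]$. So the latter path can be moved to the line $e^{-i\pi/4}\R$, where the integral is Gaussian. We obtain
\[
G_++G_-=2i\int_0^\infty e^{-(\xi+i)s}\cos(\eta s^2)\,ds+e^{-i\pi/4}\sqrt{\frac\pi\eta}\,\exp\Big(\frac{(1-i\xi)^2}{4i\eta}\Big).
\]
The last exponent equals $-r/2+i(2z-cr^2/4)$. Taking imaginary parts gives $b=b_0+b_1$.

For (a), the bound on $b_0$ is immediate. The others follow from the definition of $b$, the formula $\ell=2\int_0^\infty e^{-t}\sin(\xi t)\,dt$, and the inequalities $|\sin x|\le\min\{1,|x|\}$ and $1-\cos x\le\min\{2,x^2/2\}$.

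For (b), write $b=2\Re\int_0^\infty e^{-t}\sin(\xi t)e^{i\eta t^2}dt$ and move the contour to $\arg t=\pi/4$. This gives
\[
|b|\le2\int_0^\infty\sinh(\xi s)e^{-\eta s^2}\,ds=\frac\xi\eta\sum_{k\ge0}\frac{k!}{(2k+1)!}\,c^{-k}\le\frac{2\xi}\eta .
\]

For (c), let $g(s):=e^{-s}(1-\cos cs^2)$. Since $\ell=2\int_0^\infty e^{-\xi s}\cos s\,ds$, we have
\[
\ell-b_0=\frac2\xi\int_0^\infty g(s)\cos(s/\xi)\,ds .
\]
Integration by parts bounds this in modulus by $2\int|g'|\le2c^2\int e^{-s}(s^4/2+2s^3)\,ds=48c^2$. Plancherel's theorem in the variable $1/\xi$ gives $\int(\ell-b_0)^2d\xi=2\pi\int g^2ds$. The bounds $g\le\frac12c^2s^4e^{-s}$ and $g\le cs^2e^{-s}$ show that this is at most $\frac{315\pi}8c^4$ and at most $\frac{3\pi}2c^2$. \qed

\subsection{Proof of Lemma \ref{weights}}
The inequality $q/\omega\le\sqrt q$ follows from $1/\omega\le e^{|\zeta|^2/(6N^2)}$. We also have
\[
\frac{1-q}\omega\le(1-q)+\Big(\frac1\omega-1\Big)\le\Upsilon(|\zeta|),\qquad
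\Upsilon(s):=\min\Big\{1,\frac{s^2}{a^2}\Big\}+\min\Big\{\frac{s^2}{N^2},\Big(\frac sN\Big)^{1/3}\Big\},
\]
and $\Upsilon(s)\le1.01s^2/a^2$. The function $\Upsilon$ is concave in $s^2$, so $\Upsilon(|\zeta|)\le\Upsilon(\xi)+\Upsilon(c\xi^2)$. Direct integration gives
\[
\int_0^\infty\frac{\Upsilon(\xi)+\Upsilon(c\xi^2)}{\xi^2}\,d\xi=\frac2a+\frac5{2N}+\frac43\sqrt{\frac ca}+\frac{10}3\sqrt{\frac cN}.
\]
For $c\le1$, inserting the weight $w$ adds at most $5/a^2$. This proves \eqref{V}.

Next, $\int_0^1\kappa(\xi)\xi^{-1/2}d\xi=8/3$, $\kappa\le3/2$, and $\omega\le\min\{1,(N/\xi)^{1/3},(N/(c\xi^2))^{1/3}\}$. Hence
\[
32[m]\le\frac83+\log N+3,\qquad
32[m]\le12\Big(\frac Nc\Big)^{1/4},\qquad
32[m]\le\frac83+\frac12\log\frac Nc+\frac32,
\]
the last of these for $c\le1$. The pointwise bounds
\[
M\le\frac{\sqrt\eta}{\xi+\eta}+\frac{\sqrt N}{\xi+N}\qquad\text{and}\qquad M\le\min\{N^{-1/2},\eta^{-1/2}\}
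\]
give $[M]\le2\pi$ and $[M]\le4(cN)^{-1/4}$. These estimates imply \eqref{Aall} and \eqref{A1}.

Finally, $[\frac12\ell^2]=\int_0^\infty2\xi^{3/2}(1+\xi^2)^{-2}d\xi=\sqrt2\,\pi/4>1.1107$. For $c\le1$ we have $\ell^2|\zeta|^2\le4\xi^2$, and so
\[
[\tfrac12(1-q)\ell^2]\le2\int_0^\infty\min\Big\{\frac1{\xi^2},\frac{\xi^2}{a^2}\Big\}\frac{d\xi}{\xi^{1/2}}=\frac{32}{15}a^{-3/4}<0.0004 .
\]
This proves \eqref{gain}. \qed

\begin{thebibliography}{99}

\bibitem{BP} B.~B.~Bruce and M.~Pramanik, \emph{Two-point patterns determined by curves}, arXiv:2304.02882.

\bibitem{CM} X.~Chen and C.~Miao, \emph{Two-point polynomial patterns in subsets of positive density in $\R^n$}, arXiv:2405.15400.

\bibitem{CLS} S.~S.~Choudhary, C.-W.~Liang, and C.-Y.~Shen, \emph{A curved three-point pattern problem for fractal sets on the real line}, arXiv:2604.25561.

\bibitem{CDR} M.~Christ, P.~Durcik, and J.~Roos, \emph{Trilinear smoothing inequalities and a variant of the triangular Hilbert transform}, Adv. Math. \textbf{390} (2021).

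\bibitem{DOV} E.~DeCorte, F.~M.~de Oliveira Filho, and F.~Vallentin, \emph{Complete positivity and distance-avoiding sets}, Math. Program. \textbf{191} (2022), 487--558.

\bibitem{DKS} P.~Durcik, V.~Kova\v{c}, and M.~Stip\v{c}i\'c, \emph{A strong-type Furstenberg--S\'ark\"ozy theorem for sets of positive measure}, J. Geom. Anal. \textbf{33} (2023), Paper No.~255.

\bibitem{Fur} H.~Furstenberg, \emph{Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Analyse Math. \textbf{31} (1977), 204--256.

\bibitem{HPVZ} Z.~Hunter, C.~Pohoata, J.~Verstra\"ete, and S.~Zhang, \emph{Large point-line matchings and small Nikodym sets}, arXiv:2601.19879.

\bibitem{KM} T.~Kamae and M.~Mend\`es France, \emph{Van der Corput's difference theorem}, Israel J. Math. \textbf{31} (1978), 335--342.

\bibitem{KOS} B.~Kuca, T.~Orponen, and T.~Sahlsten, \emph{On a continuous S\'ark\"ozy type problem}, Int. Math. Res. Not. IMRN (2023); arXiv:2110.15065.

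\bibitem{LZ} A.~Logunov and D.~Zakharov, \emph{A fractal-like configuration of point-line pairs for the minimal distance problem}, preprint, 2025.

\bibitem{MPV} J.~Mateu, L.~Prat, and J.~Verdera, \emph{The capacity associated to signed Riesz kernels, and Wolff potentials}, J. Reine Angew. Math. \textbf{578} (2005), 201--223.

\bibitem{Mat} P.~Mattila, \emph{Fourier Analysis and Hausdorff Dimension}, Cambridge University Press, 2015.

\bibitem{MP} P.~Mattila and D.~Preiss, \emph{Rectifiable measures in $\R^n$ and existence of principal values for singular integrals}, J. London Math. Soc. \textbf{52} (1995), 482--496.

\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, \url{https://dlmf.nist.gov}.

\bibitem{OV} F.~M.~de Oliveira Filho and F.~Vallentin, \emph{Fourier analysis, linear programming, and densities of distance avoiding sets in $\R^n$}, J. Eur. Math. Soc. \textbf{12} (2010), 1417--1428.

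\bibitem{Poh} C.~Pohoata, \emph{The sharp exponent for the minimal distance problem}, arXiv:2607.20422.

\bibitem{Ruz} I.~Z.~Ruzsa, \emph{Difference sets without squares}, Period. Math. Hungar. \textbf{15} (1984), 205--209.

\bibitem{Sar} A.~S\'ark\"ozy, \emph{On difference sets of sequences of integers.~I}, Acta Math. Acad. Sci. Hungar. \textbf{31} (1978), 125--149.

\bibitem{Stein} E.~M.~Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\bibitem{Wat} G.~N.~Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge University Press, 1944.

\bibitem{Zhu} J.~Zhu, \emph{A quadratic Roth theorem for sets with large Hausdorff dimensions}, arXiv:2410.09716.

\end{thebibliography}

\end{document}
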